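\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\g}{\mathfrak g_P}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Gauge theory and generic $G_2$ and $\Spin(7)$ structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the Donaldson--Thomas programme of counting instantons in dimensions seven and eight, we prove the analogue of the Freed--Uhlenbeck generic metrics theorem in these dimensions. For a generic coclosed $G_2$-structure in a fixed cohomology class, and for a generic $\Spin(7)$-structure, every $SU(2)$- or $SO(3)$-instanton with non-abelian holonomy algebra is transversely cut out. The same holds in finite dimensional families. Only the geometric structure is perturbed, and the equations keep their form. On a simply connected $7$-manifold we show that generically all instantons, including the reducible ones, are nondegenerate. The method also shows that in every dimension, and for any fixed metric, the Dirac operator of a generic unitary connection has the smallest kernel allowed by its index.
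\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
On a closed oriented four-manifold, the theorem of Freed and Uhlenbeck \cite[Chapter 3]{FU} says that for a generic metric the anti-self-dual $SU(2)$-connections with non-abelian holonomy algebra are transversely cut out. Donaldson and Thomas \cite{DT}, and later Donaldson and Segal \cite{DS}, proposed to build invariants from the instanton equations attached to $G_2$- and $\Spin(7)$-structures. One of the first questions that this programme raises is the following:
\begin{center}
\textit{can the moduli space of $G_2$- or $\Spin(7)$-instantons be made regular\\ by perturbing nothing but the geometric structure?}
\end{center}
The four-dimensional proof rests on a numerical coincidence: variations of the conformal structure fill the nine-dimensional space $\mathrm{Hom}(\Lambda^2_-,\Lambda^2_+)$. In dimension eight the corresponding space $\mathrm{Hom}(\Lambda^2_{21},\Lambda^2_7)$ has dimension $147$, whereas a $\Spin(7)$-structure has only $43$ degrees of freedom at a point. In dimension seven the numbers are $98$ and $35$, and the variation must moreover be a closed form.

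The earlier transversality theorems known to us therefore enlarge the class of equations. Mu\~noz and Shahbazi \cite{MS} obtain regular moduli spaces in dimension eight by replacing the projection onto $\Lambda^2_7$ with a more general projection, or by adding holonomy terms. Ma \cite{Ma} uses holonomy perturbations in dimension seven, for projectively flat bundles. To our knowledge the question above has remained open in both dimensions. We answer it affirmatively for $SU(2)$ and $SO(3)$, the groups covered by the four-dimensional theorem.

The approach has a parallel in Ghosh's higher dimensional Seiberg--Witten equations \cite{Gh}, which build on \cite{FG}. There too a four-dimensional coincidence fails, since one-forms no longer fill $\mathrm{Hom}(S_+,S_-)$. Ghosh adjoins auxiliary forms of odd degree to get a square system of Dirac type. He then proves transversality of a canonical solution by eliminating one unknown, after which a large parameter leaves only a principal symbol to compute. We also complete our equations to square systems, eliminate, and compute a symbol. Our large parameter is the frequency of a variation of the geometric structure. The symbol then supplies the directions that the first variation misses. For the Dirac operator these directions are exactly the forms of odd degree, whose role is suggested by \cite{Gh}.

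\subsection{The equations and statement of the results}
Throughout, $M$ is closed, connected and oriented, $P\to M$ is a principal $SU(2)$- or $SO(3)$-bundle, and $\g$ is its adjoint bundle, with invariant inner product $\langle\,,\rangle$. We write $F=F_A$ for the curvature of a connection $A$. Unless stated otherwise, $*$ and $d_A^*$ refer to a fixed background metric.

In dimension seven, a \emph{coclosed $G_2$-structure} is a closed four-form $\psi$ which is pointwise equivalent to the Hodge dual of the standard three-form on $\R^7$. It determines a metric, a three-form $\varphi$ and the subbundle $\Lambda^2_{14}=\{\theta:\psi\wedge\theta=0\}$. A \emph{$G_2$-instanton} is a connection with $\psi\wedge F_A=0$. As usual \cite{DT,Wa}, we add an auxiliary field $\xi\in\Omega^0(\g)$ and write the equation as
\begin{align}
\psi\wedge F_A+*d_A\xi=0.\label{G2}
\end{align}
Applying $d_A$ shows that $d_A\xi=0$ on any solution.

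In dimension eight, a \emph{$\Spin(7)$-structure} is a four-form $\Phi$, not necessarily closed, which is pointwise equivalent to the Cayley form. It determines a metric and a splitting $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{21}$. A \emph{$\Spin(7)$-instanton} is a solution of
\begin{align}
\pi_7(F_A)=0.\label{Spin7}
\end{align}

We allow the structure to depend smoothly on $t\in T=[0,1]^k$. The case $k=0$ is that of a single structure.

\begin{definition}
An instanton $A$ for the structure at $t\in T$ is \emph{regular} if the derivative of \eqref{G2} with respect to $(t,A,\xi)$ at $\xi=0$, respectively the derivative of \eqref{Spin7} with respect to $(t,A)$, is surjective. A connection is \emph{full} if its holonomy algebra is $\mathfrak{su}(2)$.
\end{definition}

If $H^1(M;\mathbb Z_2)=0$, then $A$ is full exactly when it is not flat and $\g$ has no non-zero parallel section. In dimension seven with $k=0$, regularity is the vanishing of
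\begin{align*}
H^1_A=\{u\in\Omega^1(\g):\psi\wedge d_Au=0\}\big/d_A\Omega^0(\g).
\end{align*}
A property is \emph{generic} if it holds on a dense $G_\delta$ set in the $C^\infty$ topology.

\begin{theorem}\label{thm7}
Let $\dim M=7$, $c\in H^4(M;\R)$ and $k\geq0$. For a generic family $(\psi_t)_{t\in T}$ of coclosed $G_2$-structures in the class $c$, every full $G_2$-instanton is regular.
\end{theorem}

\begin{theorem}\label{thm8}
Let $\dim M=8$ and $k\geq 0$. For a generic family $(\Phi_t)_{t\in T}$ of $\Spin(7)$-structures, every full $\Spin(7)$-instanton is regular.
\end{theorem}

Thus over the interior of $T$ the moduli space of full instantons is a smooth manifold of the expected dimension, which is $k$ in the $G_2$ case. There are countably many bundles $P$, so the conclusions hold for all of them at once. On a simply connected $7$-manifold no instanton needs to be excluded.

\begin{theorem}\label{thmall}
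Let $M$ be a simply connected $7$-manifold and $c\in H^4(M;\R)$. For a generic coclosed $G_2$-structure in the class $c$, every $G_2$-instanton on $P$ has $H^1_A=0$. In particular the whole moduli space is discrete.
\end{theorem}

The simplest instance of the method is a linear one.

\begin{theorem}\label{thmD}
Let $M$ be a spin$^{\mathbb C}$ manifold of any dimension $n$, with a fixed metric and a fixed connection on the determinant line. Let $E\to M$ be a Hermitian vector bundle. For an open and dense set of unitary connections $B$ on $E$, the twisted Dirac operator satisfies
\begin{align*}
\dim\ker D_B=\begin{cases}|\mathrm{ind}\,D_B^+|&\text{if $n$ is even,}\\ 0&\text{if $n$ is odd.}\end{cases}
\end{align*}
\end{theorem}

Statements of this kind were proved by Anghel \cite{An} and Maier \cite{Mai} in dimensions up to four. The theorem of Ammann, Dahl and Humbert \cite{ADH} holds in all dimensions, but it concerns the untwisted operator and varies the metric.

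\begin{remark}
Donaldson and Segal \cite{DS} obtain energy bounds by asking that $\psi$ be tamed by a closed three-form. This condition is open in $\psi$ and holds for torsion-free structures. So theorems \ref{thm7} and \ref{thmall} give regular moduli spaces arbitrarily close to any torsion-free structure, with the energy bound intact. We prove nothing about the torsion-free structures themselves, about compactness, or about instantons for larger groups.
\end{remark}

\begin{remark}
Two further ingredients have earlier sources. Extracting new identities from a failure of transversality, by testing an operator of finite rank on rapidly oscillating data, goes back to Henry's work on perturbations of domains \cite{He}. The last part of the proof of theorem \ref{thm8} is the rank argument of \cite{FU}.
\end{remark}

In \S\ref{s2} we set up the elliptic systems and prove the two general lemmas on which everything rests. In \S\ref{s3} we apply them to Dirac operators and prove theorem \ref{thmD}. Theorem \ref{thm8} is proved in \S\ref{s4}, and theorems \ref{thm7} and \ref{thmall} in \S\ref{s5}.

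\section{Ellipticity and the large parameter}\label{s2}

\subsection{Auxiliary fields}\label{aux}
We recall some linear algebra; see \cite{SW}. In dimension seven, let $\nu$ be a unit vector and $V=\nu^\perp$. Then $\omega=\iota_\nu\varphi$ is a symplectic form on $V$, and
\begin{align}
\psi|_V=\tfrac12\omega^2.\label{restrict}
\end{align}
In dimension eight we identify two-forms with skew matrices, using the metric of $\Phi$. Then $\Lambda^2_7$ has a basis $J_1,\dots,J_7$ with $J_iJ_j+J_jJ_i=-2\delta_{ij}$, and the products $J_iJ_j$, $i<j$, form a basis of $\Lambda^2_{21}$. The $64$ products of at most three distinct $J_i$, taken in increasing order, are linearly independent. Every non-zero element of $\Lambda^2_7$ is invertible, and $v,J_1v,\dots,J_7v$ is an orthonormal basis for each unit vector $v$.

It follows from \eqref{restrict}, and from $\tr\big(J_i(va^T-av^T)\big)=2a^TJ_iv$, that $\Lambda^2_{14}$ and $\Lambda^2_{21}$ contain no non-zero decomposable form. Hence for a one-form $b$,
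\begin{align}
\theta\in\Lambda^2_{14}\text{ or }\Lambda^2_{21},\quad\theta\neq0,\quad b\wedge\theta=0\quad\Longrightarrow\quad b=0.\label{nodec}
\end{align}

Fix a smooth connection $A_0$. In dimension seven we consider the following system for $A$, $u\in\Omega^1(\g)$ and $\xi,\eta\in\Omega^0(\g)$:
\begin{align}
d_{A_0}^*(A-A_0)&=0,&\psi\wedge F_A+*d_A\xi&=0,\label{7a}\\
d_A^*u&=0,&\psi\wedge d_Au+*d_A\eta&=0.\label{7b}
\end{align}
In dimension eight let $\Lambda^6_7$ be the annihilator of $\Lambda^2_{21}$ under the wedge product. The system for $A$, $w\in\Omega^6_7(\g)$ and $\eta\in\Omega^0(\g)$ is
\begin{gather}
d_{A_0}^*(A-A_0)=0,\qquad\pi_7(F_A)=0,\label{8a}\\
d_Aw+*d_A\eta=0.\label{8b}
\end{gather}
Each of these four lines consists of eight $\g$-valued equations for eight new $\g$-valued unknowns, and it is elliptic in them. Indeed, wedging the symbol equation with the covector shows that the auxiliary field vanishes. Injectivity of the symbol then follows from \eqref{nodec}, or for \eqref{8b} from the invertibility of the elements of $\Lambda^2_7$.

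By integration by parts, the annihilator of the image of the derivative of \eqref{G2} consists of the solutions $u$ of \eqref{7b} with $\eta=0$ which pair to zero with the $t$-derivatives of \eqref{G2}. The same holds for \eqref{Spin7} and the solutions $w$ of \eqref{8b}. We call a solution of \eqref{7a}--\eqref{7b}, or of \eqref{8a}--\eqref{8b}, an \emph{obstruction} if its auxiliary fields vanish and $u$, or $w$, is a non-zero element of this annihilator.

By the slice theorem and the Lindel\"of property, there is a countable set of connections $A_0$ such that every smooth connection can be put in Coulomb gauge relative to one of them. So every irregular instanton occurs, up to gauge, in an obstruction for one of countably many systems.

\subsection{Analytic parameters}
Realise $M$ as a real analytic submanifold of $\R^N$, and take the induced metric as background metric. Let $\gamma_1,\gamma_2,\dots$ be the forms $t^\alpha y^\beta dy^I$ on $\R^k\times\R^N$, where $|I|=3$ in dimension seven and $|I|=4$ in dimension eight. If $\epsilon_j>0$ decrease fast enough, then
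\begin{align*}
\gamma_p=\sum_jp_j\epsilon_j\gamma_j,\qquad p\in\ell^2,
\end{align*}
has entire coefficients. Restricting to $T\times M$, we get a continuous linear map from $\ell^2$ to smooth families of forms, with dense image.

In dimension seven, let $\psi_c$ be the harmonic representative of $c$, which is analytic, and put $\psi_t=\psi_c+d\gamma_p(t)$. In dimension eight, let $\mathrm{pr}$ be the fibrewise nearest point projection onto the bundle of Cayley forms. It is an analytic submersion on a neighbourhood of that bundle in $\Lambda^4$. Put $\Phi_t=\mathrm{pr}(\gamma_p(t))$. In both cases the set $\mathcal P\subset\ell^2$ of those $p$ which define a family of structures is open, and these families are dense among the smooth ones.

\begin{lemma}\label{reduction}
Suppose that the set of $p\in\mathcal P$ which admit an obstruction with $A$ full is meagre. Then a generic smooth family admits no such obstruction. The same holds without the words ``with $A$ full''.
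\end{lemma}

\begin{proof}
By Baire's theorem the good families are dense, so it suffices to show that the bad ones form an $F_\sigma$ set. A connection is full if and only if two contractible loops have non-commuting holonomies. This condition is $C^0$-open, so the full connections form a countable union of $C^0$-closed sets. Fix one of these sets, one connection $A_0$ and an integer $m$. Consider obstructions with $A$ in the chosen set, $\|u\|_{L^2}=1$ and $\|A-A_0\|_{C^2}+\|u\|_{C^2}\leq m$, and likewise for $w$. By the Arzel\`a--Ascoli theorem and elliptic regularity, the families admitting such an obstruction form a closed set.
\end{proof}

\begin{lemma}\label{analytic}
Let $A$ be an instanton for an analytic structure. Then $A$ is analytic in a suitable analytic atlas of $P$. At every point the values of $\nabla^jF$, $j\geq0$, span the holonomy algebra. In particular, if $A$ is full, then $\g$ has no non-zero parallel section over any open set.
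\end{lemma}

\begin{proof}
Near each point there is a Coulomb gauge \cite{Uh}. In it $A$ solves an analytic elliptic system of the form \eqref{7a} or \eqref{8a}, so it is analytic \cite{Mo}. The transition functions satisfy $dg=gA'-Ag$ and are therefore analytic. For an analytic connection the infinitesimal and restricted holonomy groups coincide \cite[Chapter II, \S10]{KN}. Finally, a local parallel section commutes with all values of all $\nabla^jF$.
\end{proof}

\subsection{Differentiating along a non-meagre set}
The set of obstructions need not be a manifold. The next lemma lets us differentiate along it nevertheless, as often as we wish.

\begin{lemma}\label{persist}
Let $X,Y$ be separable Hilbert spaces, $O\subset X\times\ell^2$ an open set, and $\mathcal S:O\to Y$ a smooth map whose derivative in the $X$ direction is Fredholm. Let $Z\subset\mathcal S^{-1}(0)$ be any subset whose image under the projection $\pi$ to $\ell^2$ is not meagre. Then there is a non-empty subset $Z'\subset Z$ with the following property. For every $z\in Z'$ and every $\dot p\in\ell^2$ there is $\dot x\in X$ such that
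\begin{align*}
d_zf(\dot x,\dot p)=0\quad\text{for every smooth function $f$ on $O$ which vanishes on $Z'$.}
\end{align*}
\end{lemma}

\begin{proof}
Remove from $Z$ the union of all relatively open subsets with meagre image. Countably many of them cover this union. So the remainder $Z_1$ is non-empty, and each of its non-empty relatively open subsets has non-meagre image.

Consider pairs $(Z',W)$, where $Z'$ is a non-empty relatively open subset of $Z_1$ and $W\supset Z'$ is a smooth submanifold of $O$ on which $\pi$ is Fredholm of constant index. Such pairs exist. Indeed, near $z\in Z_1$ we may take $W=\mathcal S^{-1}(C)$, where $C$ is a finite dimensional complement of $d_z\mathcal S(X)$. By the Sard--Smale theorem \cite{Sm}, the critical values of $\pi|_W$ form a meagre set. So for any pair, $Z'$ contains a point at which $\pi|_W$ is a submersion. In particular the index is non-negative.

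Choose a pair of least index, and shrink it so that $\pi|_W$ is a submersion everywhere. Suppose that $f$ vanishes on $Z'$, and that $d_zf$ is non-zero on $T_zW$ for some $z\in Z'$. Near $z$ the set $W\cap f^{-1}(0)$ is then a hypersurface of $W$ containing $Z'$. This gives a pair of smaller index, which is impossible. Therefore any lift of $\dot p$ to $T_zW$ has the required property.
\end{proof}

We apply the lemma to the systems of \S\ref{aux}. The space $X$ consists of $t\in\R^k$ and the unknown fields, taken in a Sobolev space which embeds in $C^2$. In dimension eight we first cover the space of pairs $(t,p)$ by countably many open sets, on each of which $\Lambda^2_7$ and $\Lambda^6_7$ are identified with fixed bundles by orthogonal projection.

Fix $z\in Z'$. Each $\dot p$ gives a form $\dot\gamma=\gamma_{\dot p}(t)$ on $M$, and these forms are dense in $C^\infty$. If $Q$ is a differential expression of order at most one in the fields, we call its derivative $\dot Q$ in the direction $(\dot x,\dot p)$ its \emph{variation}. Applying lemma \ref{persist} to the values of $Q$ at points of $M$, we get
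\begin{align}
Q=0\text{ on }Z'\quad\Longrightarrow\quad\dot Q=0\text{ for all $z\in Z'$ and all }\dot p.\label{principle}
\end{align}
In particular the variations solve the linearised system, so they are smooth, and $\dot\xi=\dot\eta=0$.

\subsection{The large parameter}
We say that $\dot Q$ has \emph{order $d$} if there is a classical pseudodifferential operator $\Psi$, of order at most $d$, such that $\dot Q-\Psi\dot\gamma$ lies in a finite dimensional space of smooth sections independent of $\dot p$. The order $d$ symbol of $\Psi$ is then called the \emph{symbol} of $\dot Q$. It is evaluated on a non-zero covector $v$ and a form $\gamma$ at a point of $M$.

\begin{lemma}\label{symbol}
If $\dot Q$ has order $d$ and vanishes for all $\dot p$, then its symbol is zero.
\end{lemma}

\begin{proof}
By density and complexification, $\Psi$ maps all smooth forms into one finite dimensional space. Let $\vartheta$ be a real function with $d\vartheta\neq0$ on the support of a smooth form $\gamma$. As $r\to\infty$,
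\begin{align*}
r^{-d}\,\Psi(e^{ir\vartheta}\gamma)=e^{ir\vartheta}\,\mathrm{Sym}(\Psi)(d\vartheta)\gamma+O(r^{-1})\quad\text{in }L^2.
\end{align*}
The right hand side tends weakly to zero. The left hand side stays in a finite dimensional space, so it tends strongly to zero. Hence $\mathrm{Sym}(\Psi)(d\vartheta)\gamma=0$.
\end{proof}

So symbols are well defined, and every linear differential relation between variations gives the corresponding relation between their symbols.

To find the orders, we eliminate the unknowns one line at a time. A first order elliptic operator $L$ has a Green operator of order $-1$, which is a left inverse of $L$ modulo the projection onto $\ker L$. The terms containing $\dot t$ lie in a fixed finite dimensional space. In dimension seven both lines contain $d\gamma_p$. In dimension eight, line \eqref{8a} contains no derivative of $\Phi$, and line \eqref{8b} contains one through the bundle $\Lambda^6_7$. Therefore:
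\begin{itemize}
\item in dimension seven, $\dot A$ and $\dot u$ have order $0$;
\item in dimension eight, $\dot A$ has order $-1$ and $\dot w$ has order $0$.
\end{itemize}

\section{Dirac operators and odd forms}\label{s3}

\begin{proof}[Proof of theorem \ref{thmD}]
We write $\cl$ for Clifford multiplication, with real one-forms acting as skew-Hermitian maps. The dimension of the kernel is upper semicontinuous, so only density needs proof. Here we take $k=0$ and $B=B_0+\gamma_p$, where $p\mapsto\gamma_p\in\Omega^1(\mathfrak u(E))$ is any continuous linear map with dense image.

Let $Z$ consist of the triples $(\phi,\chi,p)$ with
\begin{align*}
D_B\phi=0,\qquad D_B\chi=0,\qquad\phi\neq0,\qquad\chi\neq0.
\end{align*}
We require $\phi$ to be positive and $\chi$ negative if $n$ is even, and $\phi=\chi$ if $n$ is odd. It suffices to show that $Z$ has meagre projection. Suppose not, and take $Z'$ from lemma \ref{persist}. We claim that on $Z'$, at every point of $M$,
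\begin{align}
\big\langle(\cl(\beta)\otimes K)\phi,\chi\big\rangle=0\quad\text{for all forms $\beta$ of odd degree and all }K\in\mathrm{End}(E).\label{odd}
\end{align}

The linearised equation is $D_B\dot\phi+\cl(\dot\gamma)\phi=0$. Pairing it with $\chi$ gives $\int\langle\cl(\dot\gamma)\phi,\chi\rangle=0$ for a dense set of $\dot\gamma$. Since $\mathfrak u(E)$ spans $\mathrm{End}(E)$ over $\mathbb C$, this proves \eqref{odd} in degree one.

Assume \eqref{odd} in degree $j\leq n-2$, and let $\beta=e^1\wedge\dots\wedge e^j$, where $e^1,\dots,e^j,v,e$ are orthonormal covectors. The variations $\dot\phi$ and $\dot\chi$ have order $-1$. The symbol of $D_B$ is $i\cl(v)$, so their symbols on $v$ and $\gamma=ie\otimes\mathrm{Id}$ are
\begin{align*}
\cl(v)\cl(e)\phi\qquad\text{and}\qquad\cl(v)\cl(e)\chi.
\end{align*}
The symbol of $\overline{\dot\chi}$ at $v$ is the conjugate of the symbol of $\dot\chi$ at $-v$. So \eqref{principle} and lemma \ref{symbol}, applied to \eqref{odd}, give
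\begin{align*}
0&=\big\langle(\cl(\beta)\otimes K)\cl(v)\cl(e)\phi,\chi\big\rangle-\big\langle(\cl(\beta)\otimes K)\phi,\cl(v)\cl(e)\chi\big\rangle\\
&=2\big\langle(\cl(\beta\wedge v\wedge e)\otimes K)\phi,\chi\big\rangle.
\end{align*}
Here we used that $\cl(v)\cl(e)$ is skew-Hermitian and commutes with $\cl(\beta)$. This proves \eqref{odd} by induction.

If $n$ is odd, the volume form acts as a non-zero scalar, so $\phi=0$. If $n$ is even, the odd forms span $\mathrm{Hom}(S_+,S_-)$ over $\mathbb C$. Then $\chi$ vanishes on the open set where $\phi\neq0$, and $\chi=0$ by unique continuation. In both cases we have a contradiction.
\end{proof}

\section{Analysis in dimension $8$}\label{s4}

\begin{proof}[Proof of theorem \ref{thm8}]
By lemma \ref{reduction} it suffices to show that, for each of our countably many systems, the set $Z$ of obstructions with $A$ full has meagre projection. Suppose not, and take $Z'$ from lemma \ref{persist}.

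We reach a contradiction in three parts. The first derives the usual first variation identity. The second differentiates it and shows that $F$ and $w$ take values in orthogonal subspaces of $\g$. The third shows that $A$ is then not full.

\medskip
\noindent\textit{Part 1.} Fix $z\in Z'$ and use the metric of its structure $\Phi$. Write $w=*_\Phi u$ with $u\in\Omega^2_7(\g)$. An endomorphism $h$ of $TM$ acts on two-forms by $h\cdot\theta=h^T\theta+\theta h$, and this action does not depend on the metric. Every variation of $\Phi$ is induced by pulling back with $(1+sh)^{-1}$ for some $h$. Differentiating the conditions $F\in\Lambda^2_{21}$ and $w\wedge\Lambda^2_{21}=0$ along such a variation gives
\begin{align}
\dot F+h\cdot F\in\Lambda^2_{21},\qquad *_\Phi\dot w-h^T\!\cdot u\in\Lambda^2_7.\label{types}
\end{align}

Wedge the first relation with $w$ and integrate. The term $\dot F=d_A\dot A$ contributes nothing, because $d_Aw=0$. Nor does the part of $h$ coming from $\dot t$, by the definition of an obstruction. The forms $\dot\gamma$ are dense and $\mathrm{pr}$ is a submersion, so
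\begin{align}
\langle(h\cdot F)\wedge w\rangle=0\quad\text{at every point, for every }h\in\mathrm{End}(TM).\label{first8}
\end{align}
This holds throughout $Z'$, and the expression does not involve $\Phi$.

The inner product of $h\cdot\theta$ with a two-form $\theta'$ is $-\tr(h^T\theta\theta')$. So \eqref{first8} is the matrix identity
\begin{align}
\langle Fu\rangle=0,\label{matrix}
\end{align}
where we multiply the matrices and take the inner product in $\g$.

\medskip
\noindent\textit{Part 2.} The variations $\dot F$ and $*_\Phi\dot w$ have order $0$. Let $F'$ and $u'$ be their symbols on a unit covector $v$ and a form $\gamma$ inducing a symmetric endomorphism $h$. We apply lemma \ref{symbol} to the relations $\dot F=d_A\dot A$ and $d_A\dot w+[\dot A\wedge w]=0$, to \eqref{types}, and to the variation of \eqref{first8}. For some $\g\otimes\mathbb C$-valued vector $a$ we obtain
\begin{gather}
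F'=va^T-av^T,\qquad F'+hF+Fh\in\Lambda^2_{21},\label{sF}\\
u'v=0,\qquad C:=u'-hu-uh\in\Lambda^2_7,\label{su}\\
\langle F'u+Fu'\rangle=0.\label{sQ}
\end{gather}

Let $e$ be a unit vector and let $J\in\Lambda^2_7$ satisfy $J^2=-1$. We choose
\begin{align*}
h=ee^T,\qquad v=Je.
\end{align*}
Then $e^Tv=0$ and $Jv=-e$. The component of $u$ along $J$ is $u_J=v^Tue$.

Multiplying the second relation in \eqref{sF} by $J$ and taking the trace gives $-2e^Ta+2e^TFv=0$. Hence
\begin{align*}
e^T\langle F'u\rangle e=-\langle e^Ta,v^Tue\rangle=-\langle e^TFv,u_J\rangle.
\end{align*}
By \eqref{su} we have $Cv=u_Je$, and so $C=-u_JJ$. Thus $u'e=ue-u_Jv$, and \eqref{matrix} gives
\begin{align*}
e^T\langle Fu'\rangle e=-\langle e^TFv,u_J\rangle.
\end{align*}
The two contributions have the same sign, so \eqref{sQ} forces $\langle e^TFv,u_J\rangle=0$.

Define a linear map $\tau:\Lambda^2_7\to\Lambda^2_{21}$ by $\tau(J)=\langle F,u_J\rangle$. We have shown that $e^T\tau(J)Je=0$ for all $e$, that is,
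\begin{align}
\tau(J)J+J\tau(J)=0\quad\text{for all }J\in\Lambda^2_7.\label{anti}
\end{align}
For $l\neq m$, the anticommutator of $J_lJ_m$ with $J_i$ is zero if $i\in\{l,m\}$, and is $2J_lJ_mJ_i$ otherwise. Taking $J=J_i$ in \eqref{anti} therefore gives
\begin{align*}
\tau(J_i)=\sum_{m\neq i}y_{im}J_iJ_m
\end{align*}
for some numbers $y_{im}$. Taking $J=J_i+J_j$ gives $y_{im}=y_{jm}$ for distinct $i,j,m$. Call this common value $y_m$. Now \eqref{matrix} reads
\begin{align*}
0=\sum_i\tau(J_i)J_i=6\sum_my_mJ_m.
\end{align*}
So $\tau=0$. In other words, at each point the images of $F$ and of $u$ in $\g$ are orthogonal.

\medskip
\noindent\textit{Part 3.} By lemma \ref{analytic}, $F$ is non-zero on a dense open set. So there is a non-empty open set on which $F$ and $u$ have constant positive ranks as maps into $\g$. The ranks add up to at most three, so one of them equals one. Locally, then, $F=\theta\otimes\sigma$ or $u=\theta\otimes\sigma$, with $|\sigma|=1$ and $\theta\neq0$.

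Take the component of $d_AF=0$, or of $d_Aw=0$, orthogonal to $\sigma$. It is $d_A\sigma\wedge\theta=0$ in the first case and $d_A\sigma\wedge*_\Phi\theta=0$ in the second. By \eqref{nodec}, or by the invertibility of $\theta\in\Lambda^2_7$, we get $d_A\sigma=0$. This contradicts lemma \ref{analytic}.
\end{proof}

\section{Analysis in dimension $7$}\label{s5}

\subsection{Two-forms in dimension $7$}
We begin with an algebraic lemma.

\begin{lemma}\label{two}
Let $\theta_1,\theta_2\in\Lambda^2_{14}$ be linearly independent, with $\theta_1^3\neq0$. If one-forms $b_1,b_2$ satisfy $\theta_1\wedge b_1+\theta_2\wedge b_2=0$, then $b_1=b_2=0$.
\end{lemma}

\begin{proof}
Suppose that $b_1,b_2$ are independent. Since $\theta_1\wedge b_1\wedge b_2=0$, the form $\theta_1$ lies in the ideal that they generate, and so $\theta_1^3=0$. This is excluded. Hence $b_i=\lambda_ib$ for some $b\neq0$, and $(\lambda_1\theta_1+\lambda_2\theta_2)\wedge b=0$. By \eqref{nodec}, $\lambda_1=\lambda_2=0$.
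\end{proof}

The next lemma contains the symbol computation. Let $Z'$ be given by lemma \ref{persist}. Call a first order expression $\Theta\in\Omega^2(\g)$ in the fields \emph{curvature-like} if $\psi\wedge\Theta=0$ on $Z'$ and $\dot\Theta=d_A\alpha+\alpha'$, where $\alpha$ and $\alpha'$ have order $0$. Both $F$ and $d_Au$ are curvature-like.

The variation of such a form has order $1$, with symbol $iv\wedge a$ for some $a$. The linearised equation is $\psi\wedge\dot\Theta+d\dot\gamma\wedge\Theta=0$, up to terms in $\dot t$. By \eqref{restrict}, its symbol on a unit covector $v$ says that
\begin{align}
a\wedge\tfrac12\omega^2=-\gamma\wedge\Theta\quad\text{on }V=\ker v.\label{symb7}
\end{align}
This determines $a|_V$.

\begin{lemma}\label{gram}
Let $\Theta_1,\dots,\Theta_m$ be curvature-like and let $c_{jl}=c_{lj}$ be constants. If
\begin{align}
\sum c_{jl}\langle\Theta_j\wedge\Theta_l\rangle=0\quad\text{on }Z',\label{wedge}
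\end{align}
then the tensor $R=\sum c_{jl}\langle\Theta_j\otimes\Theta_l\rangle\in S^2\Lambda^2$ vanishes on $Z'$.
\end{lemma}

\begin{proof}
Identity \eqref{wedge} is the first Bianchi identity for $R$. So $R$ is an algebraic curvature tensor, and it suffices to show that its sectional curvatures vanish.

Let $e_1,e_2$ be orthonormal vectors. Choose a unit vector $\nu$ orthogonal to $e_1$, $e_2$ and their cross product, and let $v$ be the dual covector. Then $e_1,e_2\in V$ and $\omega(e_1,e_2)=0$. Extend $e_1,e_2$ to a basis $e_1,e_2,e_3,f_1,f_2,f_3$ of $V$ with $\omega=\sum e^q\wedge f^q$, and choose $\gamma$ with
\begin{align*}
\gamma|_V=f^1\wedge f^2\wedge f^3.
\end{align*}
Let $iv\wedge a_j$ be the symbol of $\dot\Theta_j$. Wedging \eqref{symb7} with $f^1$, $f^2$ and $e^3$ in turn gives
\begin{align*}
a_j(e_1)=a_j(e_2)=0,\qquad a_j(f_3)=\Theta_j(e_1,e_2).
\end{align*}
By \eqref{principle} and lemma \ref{symbol}, applied to \eqref{wedge}, the three-form $\sum c_{jl}\langle a_j\wedge\Theta_l\rangle$ vanishes on $V$. Its value on $(f_3,e_1,e_2)$ is $R(e_1,e_2,e_1,e_2)$.
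\end{proof}

For $\sigma$ in a fibre of $\g$ we write $F_\sigma=\langle F,\sigma\rangle\in\Lambda^2_{14}$.

\begin{lemma}\label{cube}
If the connections occurring in $Z'$ are not flat, then $F_\sigma^3\neq0$ for some $z\in Z'$ and some $\sigma$.
\end{lemma}

\begin{proof}
Suppose that all the $F_\sigma^3$ vanish on $Z'$. Choose $z$ and $\sigma$ with $F_\sigma\neq0$. This form is not decomposable, so there is a unit covector $v$ with $F_\sigma^2|_V\neq0$. The symbol of the variation of $F_\sigma^3$ gives $F_\sigma^2\wedge\langle a,\sigma\rangle=0$ on $V$, for every $\gamma$.

Wedging with $F_\sigma|_V$ is injective on one-forms. By duality it maps $\Lambda^3V^*$ onto $\Lambda^5V^*$. So by \eqref{symb7}, $\langle a,\sigma\rangle|_V$ can be any one-form. Hence $F_\sigma^2|_V=0$, a contradiction.
\end{proof}

\subsection{Full instantons}

\begin{proof}[Proof of theorem \ref{thm7}]
As in \S\ref{s4}, suppose that the set $Z$ of obstructions with $A$ full has non-meagre projection, and take $Z'$ from lemma \ref{persist}. Put $G=d_Au$. We first show that the deformation $u$ preserves $\langle F\otimes F\rangle$. We then show that it is an infinitesimal gauge transformation on a dense open set, and finally on all of $M$.

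\medskip
\noindent\textit{Part 1.} The linearisation of \eqref{7a} is
\begin{align*}
\psi\wedge d_A\dot A+(d\dot\gamma+\dot t\cdot\partial_t\psi)\wedge F=0.
\end{align*}
Wedge it with $u$ and integrate. The first term contributes nothing, because $d\psi=0$ and $\psi\wedge G=0$. The term in $\dot t$ contributes nothing by the definition of an obstruction. So $\int d\dot\gamma\wedge\langle F\wedge u\rangle=0$ for a dense set of $\dot\gamma$. Therefore
\begin{align*}
\langle F\wedge G\rangle=d\langle F\wedge u\rangle=0\quad\text{on }Z'.
\end{align*}
View $F$ and $G$ as maps $\Lambda^2TM\to\g$. Lemma \ref{gram} now gives
\begin{align}
F^*G+G^*F=0\quad\text{on }Z'.\label{FG}
\end{align}

\medskip
\noindent\textit{Part 2.} Fix $z\in Z'$ as in lemma \ref{cube}. Let $U\subset M$ be the set where $F$ has its maximal rank and some $F_\sigma^3$ is non-zero. By analyticity, $U$ is open and dense.

If the rank were one, the Bianchi identity would give a local parallel section, as in part 3 of \S\ref{s4}. Suppose that it is two, and let $\sigma$ be a local unit section orthogonal to the image of $F$. Differentiating $\langle F,\sigma\rangle=0$ gives $\langle F\wedge d_A\sigma\rangle=0$. Choose an orthonormal basis $\sigma_1,\sigma_2$ of the image with $F_{\sigma_1}^3\neq0$. Lemma \ref{two} then gives $d_A\sigma=0$. Both cases contradict lemma \ref{analytic}. So $F$ is surjective on $U$.

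Hence $F^*$ is injective there, and \eqref{FG} shows that $\ker F\subset\ker G$. So $G=KF$ for a unique endomorphism $K$ of $\g$, and $K$ is skew by \eqref{FG}. Every skew endomorphism of $\mathfrak{su}(2)$ is inner. Thus there is a smooth section $\zeta$ of $\g$ over $U$ with
\begin{align*}
d_Au=[F,\zeta].
\end{align*}
The form $b=u-d_A\zeta$ satisfies $d_Ab=0$, and hence $[F\wedge b]=0$. In an orthonormal basis of $\g$ this reads $F_j\wedge b_l=F_l\wedge b_j$. We may choose the basis with $F_1^3\neq0$, and then lemma \ref{two} gives $b=0$. So $u=d_A\zeta$ on $U$.

\medskip
\noindent\textit{Part 3.} Differentiate $[F,\zeta]=d_Au$ repeatedly, using $\nabla\zeta=u$. On $U$ we get
\begin{align*}
[\nabla^jF,\zeta]=W_j,\qquad W_0=d_Au,\qquad W_{j+1}=\nabla W_j-[\nabla^jF,u].
\end{align*}
The tensors $W_j$ are smooth on all of $M$. By lemma \ref{analytic}, near any point of $M$ the bundle map $\zeta\mapsto([\nabla^jF,\zeta])_{j\leq m}$ is injective for some $m$. It therefore has a smooth left inverse there.

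Since $U$ is dense, it follows that $\zeta$ extends smoothly to $M$, with $u=d_A\zeta$ everywhere. As $d_A^*u=0$, we conclude that $u=0$, a contradiction. So $Z$ has meagre projection, and lemma \ref{reduction} completes the proof.
\end{proof}

\subsection{Reducible instantons}

\begin{proof}[Proof of theorem \ref{thmall}]
Here $k=0$. Since $M$ is simply connected, the holonomy group of a connection is trivial, a circle, or the whole group. The last case has just been treated. By lemma \ref{reduction}, it remains to exclude the other two for $p$ outside a meagre set.

\medskip
\noindent\textit{Part 1.} Consider \eqref{7b} for an ordinary real one-form $\theta$ in place of $u$. Let $Z$ be the set of solutions with $\eta=0$ and $d\theta\neq0$. If its projection were not meagre, then on $Z'$ we would have $\psi\wedge d\dot\theta+d\dot\gamma\wedge d\theta=0$. Pairing with $\theta$ would give $d\theta\wedge d\theta=0$. This is impossible, because $\Lambda^2_{14}$ contains no non-zero decomposable form.

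Since $b_1(M)=0$, it follows that for $p$ outside a meagre set $\mathcal P_0$,
\begin{align}
\psi\wedge d\theta=0\quad\Longrightarrow\quad\theta\text{ is exact}.\label{untwisted}
\end{align}
This settles the trivial connection.

By the description of the annihilator in \S\ref{aux}, \eqref{untwisted} also shows that every six-form can be written as $\psi\wedge d\theta+*d\eta$. If the six-form is closed, then $\eta$ is constant. So every closed six-form equals $\psi\wedge d\theta$ for some $\theta$.

\medskip
\noindent\textit{Part 2.} Let $p\notin\mathcal P_0$, and let $A$ be an instanton whose holonomy is a circle. Then $\g=\R\sigma\oplus\sigma^\perp$ with $\sigma$ parallel, and $F=\theta\otimes\sigma$ for a non-zero two-form $\theta$. Suppose that $H^1_A\neq0$. By \eqref{untwisted}, there is an obstruction with $u\in\Omega^1(\sigma^\perp)$. The six-form $\psi\wedge[u\wedge u]$ is closed and takes values in $\R\sigma$. By part 1, we can therefore solve
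\begin{align}
d_A^*u_2=0,\qquad\psi\wedge\big(d_Au_2+\tfrac12[u\wedge u]\big)+*d_A\eta_2=0\label{7c}
\end{align}
with $\eta_2=0$.

Adjoin the elliptic line \eqref{7c} to \eqref{7a}--\eqref{7b}, and let $Z$ be the set of solutions just described. Suppose that its projection is not meagre, and take $Z'$ from lemma \ref{persist}. The connection $A_s=A+su+s^2u_2$ has curvature
\begin{align*}
F_s=F+sG+s^2H+O(s^3),\qquad G=d_Au,\qquad H=d_Au_2+\tfrac12[u\wedge u].
\end{align*}
The forms $F$, $G$ and $H$ are curvature-like. The equations and their linearisations say that
\begin{align*}
\psi\wedge d_{A_s}(\partial_sA_s)=O(s^2),\qquad\psi\wedge d_{A_s}\dot A_s+d\dot\gamma\wedge F_s=O(s^3).
\end{align*}
Pairing the second relation with $\partial_sA_s$ and integrating by parts, we get $\langle F_s\wedge\partial_sF_s\rangle=O(s^2)$. Its coefficient of $s$ gives
\begin{align*}
\langle G\wedge G\rangle+2\langle F\wedge H\rangle=0\quad\text{on }Z'.
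\end{align*}
By lemma \ref{gram}, $|G(y)|^2+2\langle F(y),H(y)\rangle=0$ for every bivector $y$. In particular $\ker F\subset\ker G$.

On the dense open set where $\theta\neq0$, it follows that $G=[F,\zeta]$ for a section $\zeta$ of $\sigma^\perp$. As before, $b=u-d_A\zeta$ satisfies $[F\wedge b]=0$. Since $b$ takes values in $\sigma^\perp$, this says that $\theta\wedge b=0$, and so $b=0$ by \eqref{nodec}.

By lemma \ref{analytic}, at each point some $\nabla^jF$ is non-zero. So the argument of part 3 in the proof of theorem \ref{thm7}, applied in $\sigma^\perp$, extends $\zeta$ to $M$ and gives $u=0$. This contradiction finishes the proof.
\end{proof}

\end{document}
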